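# Isospectral sets of polygons and polyhedral surfaces are finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many compact polyhedral surfaces can have the same Laplace spectrum. No assumption is made on the genus, the number of vertices or the angles. In particular, every polygon is determined by its Dirichlet or Neumann spectrum up to finitely many possibilities. We also prove that a generic $n$-gon is determined uniquely among all polygonal domains. The proof uses the exponentially small terms of $\log\det(\Delta+\kappa^2)$. After analytic continuation to $\arg\kappa=3\pi/2$, these terms count saddle connections with positive weights.

## 1. Introduction

A *polyhedral surface* is a compact connected surface, possibly with boundary, glued from finitely many Euclidean triangles. Let $\Delta\ge0$ be its Friedrichs Laplacian. On the boundary we impose either the Neumann condition or, if the surface is orientable, the Dirichlet condition.

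**Theorem A.** *Only finitely many polyhedral surfaces, up to isometry, have a given spectrum.*

In particular, no polygon, polyhedron or translation surface has a nontrivial isospectral deformation through polyhedral surfaces.

Call an orientable polyhedral surface without interior cone points a *polygonal domain*. This includes all plane polygons, with any number of sides and holes. Let $\mathcal P_n\subset\mathbb R^{2n}$ be the open set of simple $n$-gons, with corners listed counterclockwise.

**Theorem B.** *Fix $n\geq3$ and the Dirichlet or Neumann condition. Let $E\subset\mathcal P_n$ be the set of polygons that are isospectral to a non-isometric polygonal domain. Then $E$ is locally contained in the zero set of a nonzero real-analytic function. Hence the polygons in an open dense set of full measure are determined by their spectrum among all polygonal domains.*

The isospectral polygons of Gordon, Webb and Wolpert [GWW] show that finiteness in Theorem A cannot be replaced by uniqueness, and that $E$ can be nonempty.

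**Previous results.** For closed hyperbolic surfaces, finiteness is due to McKean [Mc] and generic uniqueness to Wolpert [Wo]. For smooth surfaces and plane domains, Osgood, Phillips and Sarnak [OPS] used $\det\Delta$ to prove that isospectral sets are compact. Kokotov [Ko] computed $\det\Delta$ for closed polyhedral surfaces. Leading singularities of their wave trace were computed by Hillairet [Hi] and by Ford, Hassell and Hillairet [FHH]. The latter paper announces isospectral compactness as the subject of a sequel.

For polygons, determination was known within special classes:

- triangles [Du, GM];
- parallelograms [LR];
- non-obtuse trapezoids [HLR].

Regular and semi-regular polygons were known to be determined among convex piecewise smooth domains [EG]. For the Steklov spectrum, finiteness is known for generic convex polygons [DGMRV]. To my knowledge, Theorems A and B are new even for convex quadrilaterals.

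**Method.** The main obstacle is cancellation between orbits of equal length, which does occur in smooth billiards [KV]. For polyhedra the diffraction coefficients take both signs and can be arbitrarily small.

We group the orbits of length $T$ into an analytic function $W_T(\kappa)$ and show that it is a spectral invariant. On the ray $\arg\kappa=3\pi/2$, a saddle connection traversed back and forth contributes a term of order $|\kappa|$. Its coefficient is positive and independent of the cone angles. This gives a non-cancellation result, Proposition 7, from which both theorems follow.

The multiple-diffraction series of §3 goes back to Sommerfeld and Carslaw for one cone, and to Šťovíček [St] and Hannay and Thain [HT] for several scatterers. The idea of writing its trace as a sum over closed diffractive paths is also in [HT]. We prove the versions we need, including the case of collinear cone points.

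## 2. Preliminaries

Put $\varepsilon=-1$ for the Dirichlet condition and $\varepsilon=1$ otherwise. Let $X_+$ be the orientation double of the polyhedral surface $X$. It is closed and oriented, and $X=X_+/\sigma$ for an orientation-reversing isometric involution $\sigma$. If $X$ is closed and orientable, $X_+$ consists of two copies of $X$. A corner of angle $\alpha$ becomes a cone point of angle $2\alpha$.

We use the standard heat asymptotics [BS, Ko, NRS]:
$$
\operatorname{Tr}e^{-t\Delta}=\frac{A}{4\pi t}+\frac{\varepsilon P}{8\sqrt{\pi t}}+h+o(1),\qquad h=\frac1{24}\sum\Big(\frac{2\pi}{\beta}-\frac{\beta}{2\pi}\Big).\tag{1}
$$
Here $A$ is the area, $P$ is the perimeter, and the sum runs over the cone angles of $X_+$.

**A finite cover.** A cone point is *diffractive* if its angle is not of the form $2\pi/m$ with $m\in\mathbb N$. We remove the other cone points by passing to a cover.

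If diffractive points exist, their complement in $X$ is a flat orbifold with mirror boundary. Its fundamental group has a subgroup of index at most two that is a free product of finitely many cyclic groups. It therefore has a torsion-free, orientation-preserving normal subgroup of finite index. Take the corresponding cover and complete it.

If there are no diffractive points, $X$ is a quotient of the plane by a crystallographic group. Take the torus defined by the translation subgroup. In both cases, take two oppositely oriented copies if $X_+$ is disconnected.

We obtain
$$X=Y/\Gamma,\qquad X_+=Y/\Gamma_+,$$
where $Y$ is closed and oriented, $\Gamma$ is a finite group of isometries, and $\Gamma_+$ is its orientation-preserving subgroup, of index two.

The cone points of $Y$ are exactly the points over diffractive points. We call them *vertices* and denote their set by $V$. At a vertex, the angle $\beta$ of $Y$ is a multiple of the angle $\beta'$ of $X_+$, and
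$$2\pi\notin\beta'\mathbb Z.\tag{2}$$
Let $\tau(g)=\pm1$ be the orientation character of $\Gamma$. Put $\chi=1$ if $\varepsilon=1$ and $\chi=\tau$ if $\varepsilon=-1$. The spectrum of $X$ is that of $Y$ on functions satisfying $u(gx)=\chi(g)u(x)$.

**Segments.** A *segment* is a geodesic arc in $Y$ with no vertex in its interior. A *saddle connection* is a segment of positive length whose endpoints are vertices.

Fix a geodesic triangulation of $Y$. A segment of length $R$ crosses at most $C(1+R)$ edges, where $C$ depends only on bounds for the sides and angles of the triangles. Indeed, away from the corners of the triangles successive crossings are separated, and near a corner a segment subtends an angle at most $\pi$. A segment is determined by its endpoints and its sequence of crossings. Hence at most $Ce^{CR}$ segments of length at most $R$ join two given points.

**The diffraction kernel.** For $\nu=2\pi/\beta\notin\mathbb N$ put
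$$
d_\beta(z)=\frac1{2\beta}\Big(\cot\frac{\pi(z-\pi)}\beta-\cot\frac{\pi(z+\pi)}\beta\Big)=\frac{\sin\nu\pi}{\beta(\cos\nu\pi-\cos\nu z)}.
$$
This function is even and $\beta$-periodic, has no zeros, and decays like $e^{-\nu|\operatorname{Im}z|}$. Its poles are simple and lie at $z\equiv\pm\pi \pmod\beta$, with residues $\pm1/2\pi$. The multiplication formula for the cotangent gives
$$\sum_{j=0}^{m-1}d_{m\beta}(z+j\beta)=d_\beta(z).\tag{3}$$

If $\theta\in\mathbb R$ is not a pole, convolution with $s\mapsto d_\beta(\theta+is)$ is a contraction of $L^2(\mathbb R)$. Indeed, its Fourier multiplier is $(e^{a\xi}-e^{a'\xi})/(1-e^{\beta\xi})$, where $a,a'\in(0,\beta)$ represent $\theta-\pi$ and $\theta+\pi$.

## 3. The Green function

A *path* $\gamma$ from $x\notin V$ to $y\notin V$ is a chain of $n+1$ segments joined at vertices $p_1,\dots,p_n$, with $n\geq0$. The segment lengths are $r_0,\dots,r_n$, and $|\gamma|=\sum r_j$. At most $Ce^{CR}$ paths of length at most $R$ join two given points.

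Let $d_j$ be the diffraction kernel at $p_j$. Let $\theta_j$ be the counterclockwise angle at $p_j$ from the backward direction to the forward direction, modulo the cone angle. If $\theta_j\equiv\pm\pi$, we call $p_j$ *straight* and put $\omega_j=\pm1$. The sign is unambiguous by (2). Otherwise put $\omega_j=0$. A nearby segment can bypass a straight vertex on the right if $\omega_j=1$, and on the left if $\omega_j=-1$.

To the $j$th segment, with unit tangent $t$, attach a complex angle $\zeta_j$ and the vector $\mathbf e_j=t\cos\zeta_j+t^\perp\sin\zeta_j$. Dot products are complex bilinear. Define
$$
I_\gamma[\psi]=\frac1{4\pi}\int_{\mathbb R^{n+1}}\psi(\mathbf e_0,\mathbf e_n)\,e^{-\kappa\sum r_j\cos\zeta_j}\prod_{j=1}^n d_j(\theta_j+\zeta_j-\zeta_{j-1})\,ds,\qquad \zeta_j=c_j+is_j.\tag{4}
$$
The amplitude $\psi$ is holomorphic and of at most exponential growth for small $|\operatorname{Re}\zeta|$. The real offsets $c_j$ are small and satisfy
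$$\omega_j(c_j-c_{j-1})>0\quad\text{at each straight vertex.}\tag{5}$$
The integral does not depend on their choice. For $n=0$ we have $I_\gamma[1]=K_0(\kappa|\gamma|)/2\pi$.

Let $\gamma$ join $x_0$ to $y_0$. For $(x,y)$ near $(x_0,y_0)$, the *cluster* of $\gamma$ is the set of paths from $x$ to $y$ that are close to $\gamma$ as parametrized curves. Its members may bypass some initial and some final straight vertices of $\gamma$. A limit of paths of bounded length is a path. So, below any fixed length and for $(x,y)$ close enough, every path from $x$ to $y$ belongs to exactly one cluster. We identify nearby tangent planes by parallel transport.

**Lemma 1.** *If $|\gamma|>0$, the sum $S[\psi](x,y)$ of the integrals (4) over the cluster of $\gamma$ is continuous, and*
$$\nabla_xS[\psi]=S[\kappa\mathbf e_0\psi],\qquad \nabla_yS[\psi]=S[-\kappa\mathbf e_n\psi].$$

*Proof.* Measure complex angles from the directions of $\gamma$. The integral of a member of the cluster is then obtained from (4) as follows.

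- Multiply the integrand by $\exp\big(\kappa(x-x_0)\cdot\mathbf e_0-\kappa(y-y_0)\cdot\mathbf e_n\big)$.
- For each bypassed vertex, delete $d_j$ and set $\zeta_j=\zeta_{j-1}$.
- Translate the contours of $\zeta_0$ and $\zeta_n$ by the angles through which the first and last segments have turned.

Only the side of each pole on which the contour lies matters. So each member is given by one of finitely many integrals over fixed contours, each analytic in $(x,y)$ near $(x_0,y_0)$. In particular $S[\psi]$ is locally bounded.

We claim that
$$S[\psi](x_0,y)=I_\gamma\big[\psi\, e^{-\kappa(y-y_0)\cdot\mathbf e_n}\big].\tag{6}$$
This is clear if $y$ is on the line of the last segment. Suppose $y$ is to its left. The members follow $\gamma$ up to $p_k$ and then go directly to $y$, where $p_0=x_0$ and $\omega_{k+1}=\dots=\omega_n=-1$.

On the right side of (6), move the contour to $c_n>c_{n-1}$. This gives the member with $k=n$. A pole is crossed exactly when $\omega_n=-1$. Since its residue is $-1/2\pi$, it contributes the same integral with $d_n$ deleted and $\zeta_n=\zeta_{n-1}$. Iterating proves (6). The case of $y$ on the right is symmetric.

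The same argument applies to $x$, and it applies with any member of the cluster in place of $\gamma$. Thus the stated partial derivatives exist at all nearby points. They are locally bounded, so $S[\psi]$ is continuous. ∎

Fix a smooth function $\varrho$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The cluster sum remains continuous when each member $\gamma'$ is weighted by $\varrho(|\gamma'|-R)$. This is because the terms are bounded and their lengths all tend to $|\gamma|$ at $(x_0,y_0)$. The weighted sum is piecewise smooth with locally bounded derivatives, so its distributional gradient can be computed term by term.

**Proposition 2.** *For large $\kappa$, the kernel of $(\Delta_Y+\kappa^2)^{-1}$ is $G(x,y)=\sum_\gamma I_\gamma[1]$.*

*Proof.* Put $\lambda(r)=(1+\log_+(1/r))^{1/2}$. For $n\geq1$ and $\kappa\geq1$, the contraction property gives, on letting the offsets tend to zero,
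$$|I_\gamma[1]|\le C\lambda(r_0)\lambda(r_n)e^{-\kappa|\gamma|}.\tag{7}$$
For $y$ away from $V\cup\{x\}$, the same bound holds with any fixed polynomial amplitude in $\mathbf e_n$. The corresponding series $G[\psi]$ therefore converge locally uniformly for large $\kappa$.

Insert the weight $\varrho(|\gamma|-R)$, differentiate, and let $R\to\infty$. This gives $\nabla_yG[\psi]=G[-\kappa\mathbf e_n\psi]$. Since $\mathbf e_n\cdot\mathbf e_n=1$, the series solves $(\Delta_y+\kappa^2)G=0$ off $V\cup\{x\}$.

At $x$ the series has the correct logarithmic singularity. At distance $r$ from a vertex it is $o(\log(1/r))$, by (7). The Friedrichs Green function is bounded near the vertices. The difference of the two therefore vanishes by the maximum principle, using a positive supersolution that behaves like $\log(1/r)$ at each vertex. ∎

## 4. The trace formula

Define
$$Z(\kappa)=\frac1{|\Gamma|}\sum_{g\in\Gamma}\chi(g)\int_Y\ \sum_{\gamma:\,x\to gx,\ |\gamma|>0}I_\gamma[1]\,dx.$$
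By (7), and because the singularity of $K_0$ is logarithmic, this converges for large $\kappa$ and tends to $0$ as $\kappa\to\infty$.

A difference of resolvents is a product of Hilbert–Schmidt operators, so its trace is the integral of its kernel over the diagonal. For the eigenvalues $\lambda_j$ of $X$ we obtain
$$\sum_j\Big(\frac1{\lambda_j+\kappa^2}-\frac1{\lambda_j+\kappa_0^2}\Big)=Z(\kappa)-Z(\kappa_0)-\frac A{2\pi}\log\frac\kappa{\kappa_0}.$$
Thus $Z$ is a spectral invariant. Up to an area term, $2\kappa Z$ is the derivative of $\log\det(\Delta+\kappa^2)$.

### Cycles

A *cycle* $\mathfrak c=(e_0,\dots,e_{n-1};g)$, with $n\ge1$, consists of oriented saddle connections and an element $g\in\Gamma$ such that $e_0,\dots,e_{n-1},ge_0$ is a chain. Let $L_j$ be the length of $e_j$, and put $|\mathfrak c|=\sum L_j$ and $\tau=\tau(g)$. Define $d_j,\theta_j,\omega_j$ at the $n$ joints as before, and put
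$$\Phi=\sum_{j=0}^{n-1} L_j\cos\zeta_j,\qquad \zeta_n=\tau\zeta_0.$$
Call the cycle *exceptional* if $\tau=1$ and all its joints are straight with the same sign.

For a holomorphic, rapidly decreasing amplitude $a$ and small $\eta>0$, consider
$$\int_{\mathbb R^n}a(\zeta)\prod_{j=1}^nd_j(\theta_j+\omega_j\eta+\zeta_j-\zeta_{j-1})\,ds,\qquad\zeta_j=is_j.\tag{8}$$
The next lemma shows that this is meromorphic at $\eta=0$. Let $\langle a\rangle_{\mathfrak c}$ be the constant term of its Laurent expansion, and set
$$F_{\mathfrak c}(\kappa)=\langle e^{-\kappa\Phi}\rangle_{\mathfrak c}.$$

A *standard integral* is an integral of the form
$$S(\kappa)=\int_{\mathbb R^n}e^{-\kappa\Phi}\prod_{j=1}^nd_j(\theta_j+\zeta_j-\zeta_{j-1})\,ds,\qquad \zeta_j=c_j+is_j,\quad\zeta_n=\tau\zeta_0,\tag{9}$$
with any small offsets that avoid the poles.

**Lemma 3.** *If $\mathfrak c$ is not exceptional, then (8) is holomorphic at $\eta=0$, and $F_{\mathfrak c}$ is the standard integral with offsets satisfying (5).*

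*If $\mathfrak c$ is exceptional, then (8) has at most a simple pole, and has no pole when $a$ is odd. In this case $F_{\mathfrak c}$ is a multiple of $K_0(\kappa|\mathfrak c|)$ plus one standard integral for each $m=2,\dots,n$. That integral has angles $\theta_1,\dots,\theta_m$ and lengths*
$$L_0+(L_m+\dots+L_{n-1}),\ L_1,\ \dots,\ L_{m-1}.$$

*Proof.* Suppose the cycle is not exceptional. On the convex cone defined by (5) in $\mathbb R^{n+1}$, the form $\tau c_n-c_0$ takes both signs. For $\tau=1$, choose the increments $c_j-c_{j-1}$ suitably. For $\tau=-1$, add a constant to all the $c_j$. So (5) can be satisfied with $c_n=\tau c_0$, and we move the contour there.

Suppose the cycle is exceptional, say with all $\omega_j=1$. Move the contour to fixed offsets $c_0<\dots<c_{n-1}$, moving $\zeta_{n-1}$ first. The new integral is holomorphic at $\eta=0$. Only the pole $\zeta_{n-1}=\zeta_0+\eta$ of the last factor is crossed. Its contribution is an integral of the same kind with $n-1$ factors, with $2\eta$ in the last one.

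Repeat this step. The final term is
$$d_1(\pi+n\eta)\int a\big(\zeta,\zeta+(n-1)\eta,\dots,\zeta+\eta\big)\,ds,\qquad\zeta=is.$$
If $a$ is odd, the integral vanishes at $\eta=0$. If $a$ is even, its $\eta$-derivative vanishes there, so the constant term is a multiple of $\int a(\zeta,\dots,\zeta)\,ds$. ∎

**Proposition 4.** *There are constants $a,b,a_T,b_T$ such that the functions*
$$
W_T(\kappa)=a_T\,\kappa K_1(\kappa T)+b_Te^{-\kappa T}+\frac1{|\Gamma|}\sum_{|\mathfrak c|=T}\frac{\chi(g)}nF_{\mathfrak c}(\kappa),\qquad T>0,\tag{10}
$$
*vanish for all but finitely many $T$ in each bounded interval, and for every $R$,*
$$
2\kappa Z(\kappa)=a+\frac b\kappa-\sum_{T\le R}W_T'(\kappa)+O(e^{-\kappa R/3})\qquad(\kappa\to+\infty).\tag{11}
$$
*If $V\neq\emptyset$, then $a_T\ne0$ only if $T$ is the length of a cycle, and $b_T\neq0$ only if $2T$ is. If $V=\emptyset$, then $a_T>0$ at the length of every nonzero vector of the translation lattice.*

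*Proof.* Fix $g$ and insert the weight $\varrho(|\gamma|-R)$ in $Z$. The error is $O(e^{-\kappa R/2})$. Call a path from $x$ to $gx$ *closed* if $g$ maps its initial direction to its final direction.

*Step 1: a primitive.* For a path that is not closed, put $\mathbf e'=g_*^{-1}\mathbf e_n$ and
$$J_\gamma=I_\gamma[\Psi],\qquad\Psi=\frac{\mathbf e_0-\mathbf e'}{\kappa\,(\mathbf e_0-\mathbf e')\cdot(\mathbf e_0-\mathbf e')}.$$
If $\zeta_0,\zeta'$ are the complex angles of $\mathbf e_0,\mathbf e'$ in one frame, then
$$\Psi=\frac{\big(-\sin\frac{\zeta_0+\zeta'}2,\ \cos\frac{\zeta_0+\zeta'}2\big)}{2\kappa\sin\frac{\zeta_0-\zeta'}2}.\tag{12}$$
Differentiation in $x$ multiplies the amplitude by $\kappa(\mathbf e_0-\mathbf e')$. Hence $\operatorname{div}J_\gamma=I_\gamma[1]$.

We apply the divergence theorem to $J=\sum\varrho(|\gamma|-R)J_\gamma$. By Lemma 1, $J$ is continuous except at vertices, at fixed points of $g$, and where a path is closed.

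Closed paths with $n=0$ and $\tau=1$ come in open families of constant length $T$. They contribute a multiple of $K_0(\kappa T)$ directly to $Z$, and this defines $a_T$. All other closed paths of length at most $R+1$ have their base points on finitely many segments.

*Step 2: an estimate.* Fix $c>0$. There is $\delta>0$ such that, for $c\le|\gamma|\le R+1$ and $\kappa\geq1$,
$$|J_\gamma(x)|\le C\,r^{-1+\delta}e^{-\kappa|\gamma|/2},\qquad r=\min(1,\operatorname{dist}(x,V)).\tag{13}$$

There are finitely many combinatorial types of such paths. Within one type, measure $\zeta_0$ and $\zeta_n$ from fixed directions. The poles of the integrand then lie over a locally finite arrangement of hyperplanes in the space of real parts, and this arrangement is independent of $x$. The real part of the contour lies in a bounded set. Move it by at most $1/10$, within its chamber, to a point whose distance from the walls is bounded below.

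On the new contour,
$$|d_j|\le Ce^{-\nu_j|s_j-s_{j-1}|},\qquad|\Psi|\le Ce^{|s_0|},$$
and the exponential factor is at most $e^{-\kappa|\gamma|/2}\prod e^{-(r_j/3)\cosh s_j}$. Take $\delta<\min(1,\nu_j)$. Since $r_0\ge\min(r,c)$,
$$e^{|s_0|}e^{-(r_0/6)\cosh s_0}\le Cr^{-1+\delta}e^{\delta|s_0|}.$$
Some $r_j$ is bounded below. The decay in that $s_j$ and in the successive differences absorbs $e^{\delta|s_0|}$. This proves (13).

It follows that the terms containing $\varrho'$ contribute $O(e^{-\kappa R/2})$. It also follows that paths of length at least $c$ have no flux through shrinking circles.

*Step 3: short paths.* Along a line fixed by $g$, the short segment from $x$ to $gx$ gives a jump of constant size $1/4\kappa$, by (12). This contributes to $a$.

Around a vertex or an isolated fixed point, the short paths are those of an infinite cone or of the plane. By scaling, their total flux through circles of radius $r$ has the form $\kappa^{-2}f(\kappa r)$. All other terms in the divergence theorem converge as $r\to0$, so this one does too. Its limit is a constant times $\kappa^{-2}$, which contributes to $b$.

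*Step 4: the jump at a closed path.* Let $\gamma$ be closed at $x_0$, with $n\geq1$ or $\tau=-1$. Then $\zeta'=\tau\zeta_n$. Displace the pole in the normal component of (12):
$$\psi_\eta=\frac{\cos\frac{\zeta_0+\zeta'}2}{2\kappa\sin\frac{\zeta_0-\zeta'-\eta}2}.$$
For small $\pm\eta>0$, let $I_\pm(\eta)=I_\gamma[\psi_\eta]$. We claim that $I_\pm$ are meromorphic at $0$. We claim also that their constant terms are the limits, from the left and from the right respectively, of the normal component of the cluster's contribution to $J$, without the weight.

Let $x$ be to the left of $\gamma$. In each non-closed member of the cluster, the first segment has turned to the right. The last segment, transported by $g^{-1}$, has turned to the left. So its contour satisfies $\operatorname{Re}(\zeta'-\zeta_0)>0$. For $\eta\ge0$, its integral with amplitude $\psi_\eta$ is therefore one of finitely many fixed-contour integrals, each analytic near $(x,\eta)=(x_0,0)$.

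The only possible closed member bypasses all vertices and has $\tau=1$. For it $\zeta'=\zeta_0$, so its integral is a multiple of $1/\sin(\eta/2)$ and has constant term zero. Let $x\to x_0$ with $\eta>0$ fixed, apply Lemma 1, and then take constant terms. This proves the claim on the left. The right side is symmetric.

If $n=0$, the difference $I_+-I_-$ is the residue at $\zeta_0=0$, a multiple of $e^{-\kappa|\gamma|}/\kappa$. These terms define $b_T$.

If $n\geq1$, then $x_0$ lies on a saddle connection $e_0$, and $\gamma$ determines a cycle $\mathfrak c$. We show that the constant term of $I_+-I_-$ is
$$-\frac1{2\kappa}\big\langle\cos\zeta_0\,e^{-\kappa\Phi}\big\rangle_{\mathfrak c}.\tag{14}$$
If $\mathfrak c$ is not exceptional, $I_\pm$ can be computed on fixed contours satisfying (5) and $\pm(\tau c_n-c_0)>0$. Both are holomorphic at $0$, and the residue at $\zeta'=\zeta_0$ gives (14).

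Suppose $\mathfrak c$ is exceptional, say with all $\omega_j=1$. Then $I_+$ is holomorphic at $0$. For small $\eta<0$, the difference $I_+-I_-$ is given by the residue at $\zeta_n=\zeta_0-\eta$. Parametrize its contour by $\zeta_j=is_j+j\eta'$, where $\eta'=-\eta/n$.

The result is $-1/2\kappa$ times (8), with parameter $\eta'$ and an amplitude satisfying
$$a(s,0)=\cosh s_0\,e^{-\kappa\Phi},\qquad a(-s,-\eta')=a(s,\eta').$$
The coefficient of $\eta'$ in $a$ is odd in $s$. By Lemma 3 it does not affect the constant term. This proves (14).

*Step 5: summation.* The integral of $\operatorname{div}J$ receives minus the jump (14), integrated along $e_0$. So the cycles contribute
$$\frac1{|\Gamma|}\sum_{\mathfrak c}\chi(g)\big\langle L_0\cos\zeta_0\,e^{-\kappa\Phi}\big\rangle_{\mathfrak c}$$
to $2\kappa Z$. Those of length greater than $R$ go into the error term.

The map $(e_0,\dots,e_{n-1};g)\mapsto(e_1,\dots,e_{n-1},ge_0;g)$ permutes the cycles. It preserves the product in (8), because each $d_j$ is even. We may therefore replace $L_0\cos\zeta_0$ by $\Phi/n$. Since $\langle\Phi e^{-\kappa\Phi}\rangle_{\mathfrak c}=-F_{\mathfrak c}'$, we obtain (11).

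Finally, if $V\ne\emptyset$, a closed path with $n=0$ and $\tau=1$ can be pushed sideways until it meets a vertex. This gives a cycle of the same length. For $\tau=-1$, first double the path, replacing $g$ by $g^2$. If $V=\emptyset$, only $g=1$ contributes to $a_T$, and it contributes positively. ∎

## 5. Non-cancellation

For a function $W$ on the Riemann surface of $\log\kappa$, put
$$\Lambda(W)=\lim_{k\to+\infty}k^{-1}\,W(ke^{3\pi i/2})$$
when the limit exists. The connection formulas for Bessel functions show that $K_0$ and $K_1$ are $O(k^{-1/2})$ on this ray. So $\Lambda$ annihilates $K_0(\kappa T)$, $\kappa K_1(\kappa T)$ and $e^{-\kappa T}$.

**Lemma 5.** *Let $S$ be a standard integral (9), and let $T=\sum L_j$.*

*(a) $S$ continues holomorphically to the Riemann surface of $\log\kappa$. For every $\delta>0$, we have $|e^{\kappa T}S(\kappa)|\le C_\delta e^{\delta|\kappa|}$ when $|\kappa|\geq1$ and $|\arg\kappa|\le3\pi/4$.*

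*(b) If $\tau=-1$, or if some $L_j>T/2$, then $\Lambda(S)=0$.*

*(c) If $\tau=1$, $n=2$ and $L_0=L_1=L$, then*
$$\Lambda(S)=4\pi L(m_++m_-),\qquad m_\pm=\lim_{u\to\pm\pi}(u\mp\pi)^2\,d_1(\theta_1+u)\,d_2(\theta_2-u).$$

*Proof.* (a) Replace $ds_j$ by $d\zeta_j/i$ and use the contours
$$\zeta_j=c_j+\phi(s_j)+is_j,\tag{15}$$
where $\phi$ is odd, bounded and Lipschitz, and is the same for all $j$. A difference $\zeta_j-\zeta_{j-1}$ is real only when $s_j=s_{j-1}$, and it then equals $c_j-c_{j-1}$. This holds also for $j=n$, since $\phi$ is odd. So deforming $\phi$ crosses no pole. The integral converges for $\arg\kappa$ near $\phi(+\infty)$, which gives the continuation.

For $\alpha=\arg\kappa\in[-3\pi/4,3\pi/4]$, define $\phi$ by $\tan(\phi/2)=\tan(\alpha/2)\tanh(s/2)$. Then
$$e^{i\alpha}\big(\cos(\phi+is)-1\big)=\cosh s-\cos\phi.$$
Hence $\operatorname{Re}\,e^{i\alpha}(\cos\zeta_j-1)\ge\frac12(\cosh s_j-1)-C|c_j|$. The offsets can be scaled down without changing $S$, and the bound follows.

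(b) Let $\kappa=ke^{3\pi i/2}$, so that $e^{-\kappa\Phi}=e^{ik\Phi}$. In (15) put $s_j=x_j/k$, and let $\phi$ equal $x_j$ truncated to $[-3\pi/2,3\pi/2]$. Each contour consists of the *middle piece*
$$\zeta_j=c_j+(1+i/k)x_j,\qquad|x_j|\le3\pi/2,$$
and two vertical rays. On the rays, $|d\zeta_j|=dx_j/k$. We use three bounds.

- $|e^{ikL_j\cos\zeta_j}|=e^{kL_j\sin(c_j+\phi)\sinh(x_j/k)}\le Ce^{-L_j|x_j|/2}$.
- Each factor $d_j$ is $O(k)$. Indeed, if $x_j-x_{j-1}$ is small, the real part of its argument stays away from the poles. Otherwise the imaginary part has size at least $c/k$.
- The integral of $|d_j|$ in either of its variables is $O(\log k)$, since the poles are simple and $d_j$ decays exponentially.

Consider the region where some variable lies on a ray. Bound one factor $d_j$ by $Ck$, which opens the cyclic product into a chain. Integrate the other variables from the ends of the chain inward, and the ray variable last. That last integral is $O(1/k)$. So this region contributes $O(\log^{n-1}k)$.

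It remains to treat the cube $|x_j|\le3\pi/2$.

If $\tau=-1$, the $n$ linear forms $x_1-x_0,\dots,x_{n-1}-x_{n-2},\,-x_0-x_{n-1}$ are independent. Using them as coordinates bounds the integral by $O(\log^nk)$.

If $\tau=1$, fix the differences $x_j-x_0$ and integrate first in $x_0$. The factors $d_j$ are constant in this integration. The exponential is an amplitude bounded in $C^1$ times
$$e^{ikr\cos(x_0+x_*)},\qquad r=\Big|\sum L_je^{i(c_j+x_j-x_0)}\Big|,$$
where $x_*$ depends only on the differences. By van der Corput's lemma, this integral is $O((kr)^{-1/2})$.

If some $L_j>T/2$, then $r\ge2L_j-T>0$. The remaining integrations cost $O(k\log^{n-1}k)$. The total is $O(k^{1/2}\log^{n-1}k)$, which proves (b).

(c) Again only the cube matters. Put $u=\zeta_1-\zeta_0$ and $v=(\zeta_0+\zeta_1)/2$. The integral becomes
$$-\iint e^{2ikL\cos(u/2)\cos v}\,d_1(\theta_1+u)\,d_2(\theta_2-u)\,du\,dv.$$
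Here $r=2L|\cos(\operatorname{Re}u/2)|$. By the last estimate, only small neighbourhoods of $u=\pm\pi$ and $u=\pm3\pi$ can contribute to $\Lambda$.

Near $u=\pi$, put $u=\pi+z/k$. The contour passes above $z=0$ at a distance bounded below, and $v$ ranges over an interval close to $[-\pi,\pi]$. After division by $k$, the integrand is $O(|z|^{-2})$. For real $a$,
$$\int_{\operatorname{Im}z=1}e^{-iaz}\,\frac{dz}{z^2}=-2\pi\max(a,0).$$
Dominated convergence gives the contribution
$$2\pi L\,m_+\int_{-\pi/2}^{\pi/2}\cos v\,dv=4\pi Lm_+.$$

Near $u=3\pi$ the exponential tends to $e^{+iLz\cos v}$, and $v$ is close to $0$. The same formula gives the contribution zero. The substitution $\zeta\mapsto-\zeta$ handles $u=-\pi$ and $u=-3\pi$. ∎

**Proposition 6.** *Each function $W_T$ is a spectral invariant.*

*Proof.* The constants $a$ and $b$ in (11) are determined by $Z$. Given two isospectral surfaces, let $T$ be the least length at which their functions differ, and let $D$ be the difference.

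Integrate (11) from $\kappa$ to $\infty$, with $R$ large. This shows that $e^{\kappa T}D(\kappa)$ decays exponentially on the positive axis. By Lemmas 3 and 5(a) and the Bessel asymptotics, it has exponential type zero in a sector of opening greater than $\pi$. The Phragmén–Lindelöf principle forces $D=0$, a contradiction. ∎

Hence
$$\mathcal A=\{T>0:W_T\not\equiv0\}$$
is a spectral invariant. It has finitely many elements in each bounded interval.

Let $\mathcal E_L$ be the set of $\Gamma_+$-orbits of oriented saddle connections of length $L$. Each orbit is determined by its initial direction at a diffractive point of $X_+$.

**Proposition 7.** *Let $L>0$. Suppose that $2L$ is not a sum of saddle connection lengths smaller than $L$, repetitions being allowed. Then $\Lambda(W_{2L})$ exists and*
$$\Lambda(W_{2L})\ \ge\ \frac L{2\pi}\,\#\mathcal E_L.$$
*Equality holds if no two elements of $\mathcal E_L$ start at the same point of $X_+$.*

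*Proof.* Consider a cycle of length $2L$. By hypothesis its longest segment has length at least $L$. Suppose that length is exactly $L$ and $n\geq3$. Then $L$, and hence $2L$, is a sum of smaller lengths, which is excluded. So the cycle either has a segment longer than $L$ or consists of two segments of length $L$.

Having a segment longer than half the total length is preserved by the merging in Lemma 3. By Lemma 5(b), only cycles with $n=2$, $L_0=L_1=L$ and $\tau=1$ can contribute to $\Lambda$. For these, $\chi(g)=1$.

At $u=\pm\pi$, each of the two factors defining $m_\pm$ has a pole only if its angle is congruent to $0$ or to an appropriate one of $\pm2\pi$. Write $d_2(\theta_2-u)=d_2(u-\theta_2)$. At $u=\pi$ each residue is $1/2\pi$ in the first case and $-1/2\pi$ in the second. At $u=-\pi$ both signs are reversed. So $m_\pm$ can be negative only if one angle is $0$ and the other is $\pm2\pi$.

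If one angle is $0$, then $e_1$ lies in the $\Gamma_+$-orbit of the reverse of $e_0$. The other angle is then a multiple of $\beta'$. By (2), it is not congruent to $\pm2\pi$. Thus $m_\pm\geq0$ for every cycle.

Both angles vanish exactly for the cycles $(e,\bar e;1)$, where $\bar e$ is the reverse of $e$. Each has $m_\pm=1/4\pi^2$, so $\Lambda(F_{\mathfrak c})=2L/\pi$. The group $\Gamma_+$ acts freely on oriented saddle connections, so there are $|\Gamma_+|\,\#\mathcal E_L$ such cycles. By (10) they contribute $\frac L{2\pi}\#\mathcal E_L$.

Under the last hypothesis of the proposition, both angles of every cycle under consideration are multiples of the corresponding $\beta'$. So no other cycle contributes. ∎

In particular, the spectrum determines whether $V$ is empty. If it is not, the spectrum determines the length of the shortest saddle connection: it is the least $L$ with $\Lambda(W_{2L})>0$.

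## 6. Proof of Theorem A

A *template* is a pattern for gluing finitely many triangles, together with a quadratic form in variables $T_1,\dots,T_m$ for each edge. Substituting numbers for the variables prescribes the squared edge lengths.

**Proposition 8.** *Given $\ell,A_0,h_0>0$, there are a number $R$, a finite list of templates, and a compact set $\mathcal K$ of nondegenerate triangles with the following property. Suppose that $X$ satisfies*
$$V\ne\emptyset,\qquad A\le A_0,\qquad h\le h_0,\qquad\mathcal A\subset[2\ell,\infty).$$
*Then $X$ is obtained from a template in the list by substituting elements of $\mathcal A\cap(0,R]$, and the resulting triangles belong to $\mathcal K$.*

*Proof.* Here "bounded" means bounded in terms of $\ell,A_0,h_0$.

*Angles.* By Proposition 7, all saddle connections have length at least $\ell$. The balls of radius $\ell/2$ about the vertices are therefore disjoint embedded cones. Summing over the diffractive points of $X_+$ gives
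$$\sum\beta'\le16A_0/\ell^2.$$
The non-diffractive points contribute positively to $h$. So (1) bounds $\sum1/\beta'$. Hence the number of diffractive points is bounded, and their angles are at least some fixed $\alpha_0\in(0,\pi/2]$.

*Distance to the vertices.* Let $x\in Y$ be farthest from $V$, at distance $\rho$, and let $p$ be a nearest vertex. Unfold the Voronoi cell of $p$ in the cone at $p$. It is star-shaped and contains the ball of radius $\ell/2$. Its boundary is locally convex, because near a boundary point the cell is an intersection of half-planes.

The cell therefore contains a triangle whose sides at $p$ have lengths $\rho$ and $\ell/2$ and enclose the angle $\alpha_0$. The interior of this triangle embeds in $X_+$, which has area at most $2A_0$. Thus
$$\rho\le D:=\frac{8A_0}{\ell\sin\alpha_0}.$$

*A triangulation.* We use the Delaunay decomposition of $(Y,V)$ [MS, BoS]. It is a canonical cell decomposition whose cells are convex polygons inscribed in immersed discs with no vertex in their interior. All sides and diagonals of the cells are saddle connections. The radii are at most $D$ and the sides are at least $\ell$. So the cells have boundedly many corners and lie in a compact family of strictly convex polygons.

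Subdivide each cell barycentrically, using the midpoints of its sides and the centroid of its corners. The group $\Gamma$ permutes the resulting triangles freely, so they descend to a decomposition of $X$. They lie in a fixed compact set $\mathcal K$, and the area bound limits their number in $X$. Their squared side lengths are rational linear combinations, from a finite list, of squares of saddle connection lengths at most $2D$.

*The lengths.* Triangulate the Delaunay cells by diagonals. By the crossing estimate of §2, boundedly many saddle connections of length at most $2D$ leave any given corner of a triangle. By the angle bounds, boundedly many corners suffice to represent all $\Gamma$-orbits. Hence the distinct saddle connection lengths not exceeding $2D$ form a list $L_1<\dots<L_M$ with $M$ bounded.

Put $R=4D$. By Proposition 7, for each $j$ one of the following holds:

- $2L_j\in\mathcal A\cap(0,R]$;
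- $2L_j$ is a sum of at most $R/\ell$ terms taken from $L_1,\dots,L_{j-1}$.

By induction, each $L_j$ is given by one of finitely many linear forms evaluated at elements of $\mathcal A\cap(0,R]$. This produces the templates. ∎

Now fix a spectrum. It determines $A$, $h$, $\mathcal A$, and whether $V$ is empty. If $V\neq\emptyset$, Proposition 8 leaves finitely many surfaces, because $\mathcal A\cap(0,R]$ is finite.

If $V=\emptyset$, then $X$ is the quotient of the plane by a crystallographic group. Its translation lattice has covolume at most $12A$. By Proposition 4, the lengths of its nonzero vectors lie in $\mathcal A$. These lengths are bounded below, so by Minkowski's theorem a reduced basis $v_1,v_2$ has bounded lengths. There are then finitely many possibilities for $|v_1|,|v_2|,|v_1-v_2|$, and hence for the lattice. Each lattice belongs to finitely many crystallographic groups up to Euclidean conjugacy. This proves Theorem A. ∎

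## 7. Proof of Theorem B

We first prove uniqueness on one open set of polygons, and then spread it by analytic continuation.

### An open set of spectrally determined polygons

Consider a convex $n$-gon $X$ close to the regular one of side $1$, such that:

- its side lengths are distinct, lie in $(0.95,1.05)$, and none is the average of two others;
- its angles are distinct, and none has the form $\pi/m$.

Such polygons form a nonempty open set. For them we may take $Y=X_+$.

Every saddle connection other than a side has length greater than $1.3$. Indeed, in the regular polygon the diagonals have length at least $\sqrt2$. Moreover, the distance from a corner to a side not containing it is at least $\sqrt3/2$. This bounds below both the first and the last leg of any trajectory with reflections. These bounds change little under a small perturbation.

**Proposition 9.** *A polygonal domain $X'$ isospectral to such an $X$ is isometric to it.*

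*Proof.* *Step 1: short saddle connections.* The two surfaces have the same shortest saddle connection length. Since $3\cdot0.95>2\cdot1.3$, Proposition 7 applies to both for all $L\le1.3$.

For $X$ it gives $\Lambda(W_{2L})=L/\pi$ if $L$ is a side length, and $0$ otherwise. So the saddle connection lengths of $X'$ up to $1.3$ are exactly the side lengths of $X$.

Fix such a length $L$. For $X'$ we have $1\le\#\mathcal E_L\le2$, and the equality case of Proposition 7 excludes $1$. Write $\mathcal E_L=\{e,f\}$.

*Step 2: $e$ is a boundary arc with distinct endpoints.* Reversal $\iota$ and the involution $\sigma$ both act on $\{e,f\}$. Since $X'$ has no interior cone points, $\sigma$ fixes every diffractive point of $X'_+$.

Suppose first that one of $e,f$ has distinct endpoints in $X'_+$. Then $\iota$ exchanges $e$ and $f$, and $\sigma$ fixes each. So $e$ runs along $\partial X'$. At a corner of angle $\pi/m$ it either continues along the boundary or turns back. Turning back would return it to its starting point. Hence it is a boundary arc of length $L$ between two consecutive, distinct diffractive corners.

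We must exclude the other case, in which $e$ and $f$ are both loops. For $X$ there is no cycle of length $L$, so $W_L$ is a multiple of $e^{-\kappa L}$. For $X'$ the cycles of length $L$ have one segment. Summing over vertex stabilizers by (3), we obtain
$$W_L=a\,\kappa K_1(\kappa L)+b\,e^{-\kappa L}+\frac12\int_{\mathbb R} e^{-\kappa L\cosh s}\big(H_0+\varepsilon H_1(s)\big)\,ds$$
for some constants $a,b$. In the following description, kernels and angles are those of $X'_+$.

- The constant $H_0$ is the sum over $w\in\{e,f\}$ of $d(\theta)$, where $\theta$ is the angle from $\iota w$ to $w$. At a pole we take the finite part.
- The function $H_1$ is the sum over $w$ of $\frac12\big(d(\theta+2is)+d(\theta-2is)\big)$, where $\theta$ is the angle from $\iota w$ to $\sigma w$. A pole at $s=0$ only changes $b$.

The function $H_1$ is even, real-analytic and decaying. Comparing asymptotic expansions as $\kappa\to\infty$ gives $a=0$ and $H_0+\varepsilon H_1\equiv0$. Hence $H_0=0$ and $H_1\equiv0$. There are three cases.

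- Suppose $\iota=\sigma$ on $\{e,f\}$. Both angles in $H_1$ are $0$. The two terms have poles at $2is=\pi$ with equal residues, so $H_1\not\equiv0$.
- Suppose $\iota$ fixes $e,f$ and $\sigma$ exchanges them. They then start at the same point, and $H_0=2d(0)\neq0$.
- Suppose $\sigma$ fixes $e,f$ and $\iota$ exchanges them. They are then the two boundary directions at one corner. The angles in $H_1$ are half the cone angle $\beta$, so $H_1=2d(\beta/2+2is)\not\equiv0$.

Each case is a contradiction.

*Step 3: the angles at the ends of the arc.* For either surface, let $p,q$ be the endpoints of the arc of length $L$. Put $D_p(u)=d_{\beta_p}(2iu)$, where $\beta_p$ is twice the angle of the corner $p$, and define $D_q$ likewise.

By our assumptions on the side lengths, a cycle of length $2L$ has either one segment or two segments of length $L$. By (3), the latter cycles contribute a universal nonzero multiple of
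$$B(\kappa)=\iint_{\mathbb R^2} e^{-2\kappa L\cosh u\cosh v}\,D_q(u)\big(D_p(u)+\varepsilon D_p(v)\big)\,du\,dv.$$

The expansion of $e^{2\kappa L}B$ contains only negative integer powers of $\kappa$. The other terms of $e^{2\kappa L}W_{2L}$ contain only a constant and powers in $\mathbb Z+\frac12$. So the two surfaces give the same expansion of $B$.

By the analytic Morse lemma, $B$ is the Laplace transform of a function that is real-analytic on $[2L,\infty)$. The expansion determines the Taylor series of that function at $2L$. Hence the two surfaces give the same $B$.

Put $M[F]=\int_{\mathbb R} F(u)\cosh^{-z}u\,du$. The Mellin transform of $B$ is $\Gamma(z)(2L)^{-z}$ times
$$M[1]\,M[D_pD_q]+\varepsilon M[D_p]\,M[D_q].\tag{16}$$
Let $\nu_p=2\pi/\beta_p$, and label the ends so that $\nu_p\le\nu_q$. The function $D_p$ has constant sign, and at infinity it has a convergent expansion in powers of $e^{-2\nu_p|u|}$ with nonzero first term. So $M[D_p]$ is meromorphic, its rightmost pole is $-2\nu_p$, and it has no real zero to the right of that pole. The same holds for $q$.

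The poles of $M[1]$ are even integers. The function $M[D_pD_q]$ is holomorphic for $\operatorname{Re}z>-2\nu_p-2\nu_q$. Since $\nu_p\notin\mathbb N$, the point $-2\nu_p$ is the rightmost pole of (16) outside $2\mathbb Z$. So $D_p$ is the same for both surfaces.

Let $F$ be the difference of their functions $D_q$. Let $\mathbb E$ denote expectation for the probability measure proportional to $\cosh^{-z}u\,du$. By (16),
$$\mathbb E[D_pF]+\varepsilon\,\mathbb E[D_p]\,\mathbb E[F]=0\qquad(z>0).\tag{17}$$
As $z\to\infty$ we have $\mathbb E[u^{2j}]\sim(2j-1)!!\,z^{-j}$. Suppose $F\neq0$.

If $\varepsilon=1$, let $cu^{2j}$ be the first nonzero Taylor term of $F$. The left side of (17) is asymptotic to $2cD_p(0)\,\mathbb E[u^{2j}]$, which is nonzero.

If $\varepsilon=-1$, let $cu^{2j}$ be the first nonconstant Taylor term of $F$. It exists because $F$ decays. The left side of (17) is asymptotic to
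$$\tfrac12\,c\,D_p''(0)\big((2j+1)!!-(2j-1)!!\big)z^{-j-1},$$
and $D_p''(0)\ne0$. Both cases contradict (17). So the arc in $X'$ has the same pair of end angles as the side of $X$.

*Step 4: assembly.* We have found $n$ distinct boundary arcs of $X'$, whose total length is the perimeter of $X$. By (1), they make up all of $\partial X'$.

Each angle of $X$ occurs at exactly two ends of these arcs, and each diffractive corner of $X'$ joins two ends. Since the angles of $X$ are distinct, the arcs are joined in the same cyclic order as in $X$. A further corner of angle $\pi/m$ with $m\geq2$ would increase $h$, so there is none.

By the Gauss–Bonnet theorem, $X'$ is a disc. Its developing map is an orientation-preserving local isometry that takes $\partial X'$ homeomorphically onto a copy of $\partial X$. By the degree formula, it is an isometry onto that copy of $X$. ∎

### Continuation

Call a subset of a ball $U\subset\mathcal P_n$ *thin* if it lies in the zero set of a nonzero real-analytic function on $U$. Finite unions of thin sets are thin.

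**Lemma 10.** *Every $X_*\in\mathcal P_n$ lies in a ball $U$ such that either $U\cap E$ or $U\setminus E$ is thin.*

*Proof.* Take a small ball $U$ about $X_*$. The polygons with no diffractive corner form a thin set, which we ignore.

For $X\in U$, billiard trajectories joining corners have lengths bounded below. Those of bounded length have boundedly many reflections, by the crossing estimate. By unfolding, their lengths are among finitely many functions $|v(X)|$ with $v$ real-analytic. After shrinking $U$, the lower bound lets us discard those with $v(X_*)=0$, and the remaining functions $|v|$ are analytic.

By Proposition 4, twice any element of $\mathcal A(X)$ is a sum of such lengths. So $\mathcal A(X)$ is bounded below uniformly on $U$. For fixed $R$ and small $U$, the elements of $\mathcal A(X)\cap(0,R]$ are values at $X$ of finitely many analytic functions.

Now apply Proposition 8 to all polygonal domains isospectral to members of $U$. Substitute these analytic functions into the templates that occur. After shrinking $U$, discard the substitutions whose triangles at $X_*$ do not all belong to $\mathcal K$. The others give nondegenerate triangles throughout $U$. We obtain finitely many families $X_j'(X)$, $X\in U$, of triangulated surfaces with analytic edge lengths. Every polygonal domain isospectral to $X$ is one of the $X_j'(X)$.

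In such a family, $\operatorname{Tr}(\Delta+1)^{-k}$ is real-analytic for each integer $k\geq2$. To see this, identify the surfaces by piecewise affine maps. The energy form and the $L^2$ form are then represented by operators $Q$ and $N$ on a fixed space $H^1$ or $H_0^1$. The family $Q$ is analytic in the operator norm. The family $N$ is a combination, with analytic coefficients, of finitely many fixed operators, which are Hilbert–Schmidt by Weyl's law. Finally, $(\Delta+1)^{-1}=(Q+N)^{-1}N$.

These traces determine the spectrum. Hence the set
$$Z_j=\{X\in U: X'_j(X)\text{ has no interior cone point and is isospectral to }X\}$$
is defined by analytic equations. It is either thin or all of $U$.

Suppose $Z_j=U$. Then $X_j'(X)$ is isometric to $X$ exactly when it is a disc whose boundary has the same cyclic sequence of sides and angles, as in Step 4 above. This is a finite union of analytic conditions, one for each way of matching the corners of $X$ with boundary vertices of the triangulation. So it holds either on all of $U$ or on a thin set.

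If the second alternative occurs for some $j$ with $Z_j=U$, then $U\setminus E$ is thin. Otherwise $U\cap E$ is thin. ∎

The two alternatives in Lemma 10 cannot hold on overlapping balls. The space $\mathcal P_n$ is connected: by successively flattening ears, any simple polygon can be deformed to a triangle with marked points on its sides, and then to a regular polygon. So the same alternative holds everywhere.

By Proposition 9, some nonempty open set is disjoint from $E$. Therefore $E$ is locally thin everywhere. This proves Theorem B. ∎
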